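# The analytic Langlands correspondence for $\mathrm{PGL}_2$ in genus 0 with cuspidal and degenerate wild ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Klyuev and Wang studied Hecke operators for $\mathrm{PGL}_2$ on $\mathbb P^1_{\mathbb C}$ with principal series ramification along a non-reduced divisor $D$. We allow any irreducible unitary representation of $\mathrm{PGL}_2(\mathcal O_D)$ that is tempered at the simple points of $D$, where $\deg D\ge4$. If no local component is degenerate, we prove that the Hecke operators are compact, that their spectrum is simple, and that it is given by all real opers. This includes irregular singularities of half-integral slope and divisors supported at one or two points. If some component is degenerate and the nondegenerate ones have total multiplicity at least three, the spectrum is still simple and carried by real opers, but it is purely continuous.

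## 1. Introduction

### 1.1. Analytic Langlands correspondence

The analytic Langlands correspondence of Etingof, Frenkel and Kazhdan [EFK1–EFK4] concerns Hecke operators acting on half-densities on the moduli space of $G$-bundles on a curve. Over $\mathbb C$ it predicts, following Teschner [Te], that their eigenvalues correspond to real opers. In the ramified version [EFK4] one also fixes an effective divisor $D$ and a unitary representation of $G(\mathcal O_D)$.

Let $G=\mathrm{PGL}_2$ and let the curve be $\mathbb P^1$. For reduced $D$, compactness and simplicity of the spectrum were proved in [EFK3], together with the bijection with real opers for four and five points. Ambrosino and Teschner [AT] obtained the bijection for any number of points carrying spherical principal series with nonzero parameters. Compactness for parabolic bundles in every genus was recently proved by Polishchuk [Po].

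Non-reduced divisors were considered by Klyuev and Wang [KW]. They use principal series representations and keep three points simple. They prove that the Hecke operators are compact, self-adjoint and commuting, and that their eigenvalues solve oper equations. They leave open multiplicity one, the extension of the Gaudin Hamiltonians, and the description of the opers that occur.

### 1.2. Summary of the paper

Let $D=\sum n_pt_p\subset\mathbb C$ have degree $N\ge4$, and put
$$P=\prod(z-t_p)^{n_p},\qquad R=\mathbb C[z]/(P)=\prod R_p,\qquad d=N-3 .$$
Let $\rho=\bigotimes\rho_p$ be an irreducible unitary representation of $G(R)$. We assume that $\rho_p$ does not factor through a smaller level, since otherwise we can decrease $D$. If $n_p=1$, we assume that $\rho_p$ is tempered, that is, in the unitary principal series.

The infinitesimal character of $\rho$ is a polynomial $Q$ of degree less than $N$ (Section 2.1). It determines the opers
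$$\partial^2-q_\mu,\qquad q_\mu=\frac{Q}{P^2}+\sum_{j=0}^{d-1}\mu_jr_j,\qquad r_j=\frac{x^j}{P(x)},\qquad \mu\in\mathbb C^d .$$
We call the point $t_p$

- *principal* if $n_p=1$ or $Q(t_p)\ne0$;
- *cuspidal* if $n_p\ge2$ and $Q$ has a simple zero at $t_p$;
- *degenerate* if $n_p\ge2$ and $Q(t_p)=Q'(t_p)=0$.

Principal points carry the representations used in [KW]. At a cuspidal point $q_\mu$ has a pole of odd order $2n_p-1$. Let $N_0$ be the total multiplicity of the nondegenerate points.

A *real solution* is a nonzero function $\beta:\mathbb C\setminus D\to\mathbb R$ such that $\partial^2\beta=q_\mu\beta$ for some $\mu$ and $\beta=O(|x-t_p|^{1/2})$ at every $t_p$. An oper is *real* if it has a real solution. At irregular points this is a reality condition on the Stokes data (Remark 2.7). The quantity
$$\kappa(\beta)=|\partial\beta|^2-\beta\,\partial\bar\partial\beta$$
is constant. Let $\mathcal S$ be the set of real solutions with $\kappa=1$. If $N_0\geq3$, each real oper contributes exactly one pair $\pm\beta$ to $\mathcal S$ (Lemma 2.5).

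The Hecke operators $H_x$ are defined in Section 3. They act on a Hilbert space $\mathcal H=\mathcal H^0\oplus\mathcal H^1$, whose summands correspond to bundles of even and odd degree.

**Theorem 1.1.** *Suppose that $N\ge4$ and $N_0\ge3$.*

1. *The operators $H_x$ are bounded, self-adjoint, mutually commuting and norm-continuous in $x$. There are a measure $\sigma$ on $\mathcal S$ and a unitary isomorphism $\mathcal H\cong L^2(\mathcal S,\sigma)$ under which $H_x$ is multiplication by $\beta(x)$. In particular, the joint spectrum is simple and the common kernel is zero. The Gaudin Hamiltonians extend to the normal operators of multiplication by $\mu_j$.*
2. *If no point is degenerate, then the $H_x$ are compact, $\mathcal S$ is countable, and every point of $\mathcal S$ has positive mass. Thus the joint eigenvalues are exactly the functions $\pm\beta$ attached to all real opers, each with multiplicity one.*
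3. *If some point is degenerate, then $\sigma$ has no atoms. Hence there is no joint eigenvector, and no nonzero $H_x$ is compact.*

The condition $N_0\geq3$ is automatic in case (2), and it holds whenever there are three simple points. We do not treat complementary series, or degenerate points when $N_0\le2$. In case (3) we do not determine the support of $\sigma$.

The integrals of unitary operators used in [KW] need not converge absolutely in this generality. We work instead in the Kirillov model, which does not depend on $\rho$. It leads to Sklyanin's separated variables [Sk, Fr], and our use of symmetry in these variables follows [AT]. In Section 3 we prove an operator form of the identity $\kappa(\beta)=1$. In Section 4 we obtain an eigenfunction expansion for reduced divisors. In Section 5 we pass to the limit in this expansion, in the manner of Levitan's proof of the singular Sturm–Liouville expansion. Section 6 finishes the proof.

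## 2. Preliminaries

### 2.1. Gaudin Hamiltonians

Let $\mathcal P_k$ be the space of polynomials of degree at most $k$, and identify $R$ with $\mathcal P_{N-1}$. For $a\in R$, let $\operatorname{Res}a$ be the coefficient of $z^{N-1}$, and let $\operatorname{Nm}a$ be the determinant of multiplication by $a$. With orthogonality taken for the pairing $\operatorname{Res}(ab)$, we have
$$\mathcal P_k^\perp=\mathcal P_{N-2-k},\qquad \operatorname{Res}\frac a{x-z}=\frac{a(x)}{P(x)},\qquad |\operatorname{Nm}(z-x)|=|P(x)| .$$

Let $V$ be the space of $\rho$ and $V^\infty$ its Fréchet space of smooth vectors. For $Y\in\mathfrak{sl}_2$ and $r\in R$, denote by $Y(r)$ and $\bar Y(r)$ the holomorphic and antiholomorphic parts of the action of $Y\otimes r$. Put $Y_x=Y(1/(x-z))$ and
$$\mathsf G(x)=\tfrac14h_x^2+\tfrac12(e_xf_x+f_xe_x)=\tfrac14h_x^2+\tfrac12\partial_xh_x+e_xf_x .$$
This operator commutes with $G(\mathbb C)$. The polynomial $P(x)^2\mathsf G(x)$ is central modulo $P(x)$, and the scalar by which it acts is $Q$.

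Hence $\Xi(x)=P(x)(\mathsf G(x)-q_0(x))$ is a polynomial of degree at most $d+1$. Expansion at infinity shows that its coefficients of $x^{d+1}$ and $x^d$ lie in $\mathfrak{sl}_2(\mathbb C)\cdot U(\mathfrak{sl}_2(R))$. The other coefficients $\mathsf G_0,\dots,\mathsf G_{d-1}$ are the Gaudin Hamiltonians.

### 2.2. Representations of $\mathrm{PGL}_2(\mathbb C[\varepsilon])$

Put $\mathsf n(r)=\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)$, $\mathsf t(u)=\operatorname{diag}(u,1)$ and $\psi(r)=\exp(2i\operatorname{Re}\operatorname{Res}r)$. The *Kirillov representation* of the Borel subgroup $B(R)$ on $L^2(R)$ is
$$(\mathsf n(r)v)(a)=\psi(ra)v(a),\qquad(\mathsf t(u)v)(a)=|\operatorname{Nm}u|\,v(ua).\tag{2.1}$$
Up to isomorphism, it is the only irreducible representation whose $\mathsf n(R)$-spectrum is the open orbit $R^\times$.

Fix a point $t=t_p$. Write $n=n_p$, $\varepsilon=z-t$, and $\tilde Q=\varepsilon^{2n}q_0\bmod\varepsilon^n$. The next lemma is an application of Mackey theory, parallel to the construction of regular representations over finite rings [SS]. See [BK] for related representations over other local fields.

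**Lemma 2.1.**

(a) *The restriction of $\rho_p$ to $B(R_p)$ is the Kirillov representation.*

(b) *If $t$ is principal, then $\rho_p$ is induced from a character $\theta(u)=\exp(2i\operatorname{Im}\operatorname{Res}_t(\omega\log u))$ of $B(R_p)$. Here $\omega$ is a polar part of order $n$ (at most $1$ if $n=1$) with residue $\lambda\in\frac12\mathbb Z+i\mathbb R$, and*
$$q_0=\omega^2-\tfrac14(x-t)^{-2}+O((x-t)^{-n}).\tag{2.2}$$

(c) *For $n\ge2$, every $\tilde Q$ with $\tilde Q(0)=0$ comes from exactly one $\rho_p$. In the model (2.1), each $\rho_p(g)$ is strongly continuous in $\tilde Q$.*

*Proof.* The case $n=1$ is classical [JL, §6]. Let $n\ge2$, $k=\lfloor n/2\rfloor$ and $m=n-k$, and let $K_j$ be the congruence subgroups. For $X\in\mathfrak{sl}_2(R_p)$ put
$$\chi_X(\exp Y)=\exp\big(2i\operatorname{Re}[\varepsilon^{n-1}]\operatorname{tr}XY\big).$$
The group $K_m$ is abelian and normal, and the orbits in its dual are algebraic. So $\rho_p$ is induced from an irreducible representation $\rho_0$ of the stabilizer of some $\chi_X|_{K_m}$. The level assumption gives $X\not\equiv0\bmod\varepsilon$. The stabilizer is $C_XK_k$, where the centralizer $C_X=R_p[X]^\times/R_p^\times$ is abelian.

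If $n$ is even, $\rho_0$ is a character, and we put $K'=K_m$.

If $n$ is odd, $C_X\cap K_k$ acts by a character. Changing $X$ by a multiple of $\varepsilon^k$, we may assume that this character is $\chi_X$. The commutator makes $K_k/(C_X\cap K_k)K_m$ a symplectic plane. A Borel subalgebra containing $X\bmod\varepsilon$ gives a $C_X$-stable Lagrangian line in it, with preimage $K'$. The character $\chi_X$ of $K'$ is $C_X$-invariant. So $\rho_0$ is induced from a character of $C_XK'$, and it is irreducible on $K_k$.

In both cases $\rho_p=\operatorname{Ind}_{C_XK'}\theta$ for a character $\theta$.

Conjugate $X$ to a companion matrix with $X_{21}=1$, and write $B=B(R_p)$. Then $C_XB$ is open and dense, $C_X\cap B=1$, and $K_k=(C_X\cap K_k)(B\cap K_k)$. Hence $\rho_p|_B=\operatorname{Ind}_{B\cap K_k}^B\rho_0$, and $\rho_0$ is irreducible on $B\cap K_k$. The latter group is the stabilizer in $B$ of $\chi_X|_{B\cap K_m}$, so $\rho_p|_B$ is irreducible. It has no $\mathsf n(\varepsilon^{n-1}\mathbb C)$-invariant vectors, which proves (a).

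We have $\tilde Q(0)=\det X\bmod\varepsilon$. If this is nonzero, take $X$ diagonal. Then $C_XK'$ is generated by the torus, $N^+(\varepsilon^kR_p)$ and $N^-(\varepsilon^{n-k}R_p)$, where $N^\pm$ are the root subgroups. Replacing $k$ by $k-1,\dots,0$ in turn exchanges two Lagrangians in a Heisenberg subquotient at each step, which does not change the induced representation. So $\rho_p$ is induced from $B$. Evaluation at the identity kills $e_x$ and turns $\frac12h_x$ into $\omega+n/(2(x-t))$. This gives (2.2).

If $\tilde Q(0)=0$, the group $C_XK'$ is unipotent. We can then choose the companion matrix $X$ so that $\theta=\chi_X$. Evaluating the central coefficients of $\mathsf G(x)$ at the identity gives $\tilde Q=\det X$. Conversely, each such $X$ defines a representation, which is irreducible by the argument for (a).

Finally, $\rho_p|_B=\operatorname{Ind}_{B\cap K'}^B\chi_X$ does not depend on $\det X$. In this model $g$ acts by a birational substitution and a cocycle, both obtained from the decomposition $C_XB$. They are continuous in $X$, which proves (c). ∎

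From now on $V=L^2(R)$, with the action (2.1). Smooth vectors are smooth functions on $R^\times$, and they have no common zero. Multiplication by polynomials and by functions in $C_c^\infty(R)$ preserves $V^\infty$. Hence
$$V_c:=C_c^\infty(R^\times)\subset V^\infty .$$
We have $P(x)e_x=i\,a(x)$. Therefore the congruence $P^2\mathsf G\equiv Q \pmod P$ expresses each $f(r)$ as a differential operator on $R^\times$, depending continuously on $Q$.

Put $\alpha_p=n_p-\frac14$ at nondegenerate points and $\alpha_p=0$ at degenerate ones. Let $a_p$ be the image of $a$ in $R_p$, and set
$$\Omega(a)=\prod|a_p|^{-\alpha_p},\qquad\alpha=\sum\alpha_p\ge\tfrac34N_0>2 .$$

**Lemma 2.2.** *For every $k$, $\|(1+|a|)^k\Omega v\|_{L^2}$ is a continuous seminorm on $V^\infty$.*

*Proof.* By the closed graph theorem and tensor products, it suffices to show that $|a|^{-\alpha_p}v\in L^2$ for smooth vectors $v$ of one nondegenerate $\rho_p$.

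If $n=1$, then $|v|$ is the modulus of the Fourier transform of a function that is $O((1+|u|)^{-2})$. So $v\in L^s$ for $2\le s<\infty$, and Hölder's inequality applies.

For $n\geq 2$ we use Casselman's method. Let $I\subset V_p^\infty$ be the span of all $e(r)v$ and $\bar e(r)v$. On $V_p^\infty/I$, the operators $\eta=(x-t)^n\big(\frac12h_x-\frac n{2(x-t)}\big)$ satisfy
$$\eta^2=\tilde Q\pmod{(x-t)^n}.$$

At a cuspidal point this gives $\eta_0^2=0$ and $2\eta_0\eta_1=\tilde Q'(0)\ne0$. Thus $I=V_p^\infty$. Iterating, we get $|a|^{-\gamma}v\in L^2$ for all $\gamma\geq0$.

At a principal point it gives $\eta=s\,(x-t)^n\omega$ for an involution $s$. This involution is induced by a scalar multiple $Z$ of $h(\varepsilon^{n-1})$. In the same way, $Z^*$ induces an involution $s'$ describing the antiholomorphic action.

Put $Y=(Z-Z^*)/2i$. Then $Y(1+Y^2)$ maps $V_p^\infty$ into $I$. The operator
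$$(1+Y^2)^{-1}=\tfrac12\int_{\mathbb R} e^{-|y|}e^{iyY}dy$$
preserves $V_p^\infty$, because $e^{iyY}$ comes from a unipotent one-parameter subgroup. Hence $YV_p^\infty\subset I$ and $s=s'$.

It follows that the radial Euler operator $E=\frac12(h(1)+\bar h(1))-n$ acts on $V_p^\infty/I$ by $s(\lambda-\bar\lambda)$. So $g=(E^2+\nu^2)v$ lies in $I$, where $\nu=2\operatorname{Im}\lambda$, and
$$v(a)=\int_1^\infty\frac{\sin(\nu\log y)}{\nu}\,g(ya)\,\frac{dy}y .$$
For $\nu=0$ the kernel is $\log y$. This integral operator is bounded on $L^2(|a|^{-2\gamma}da)$ for $0\le\gamma<n$. Since $g\in I$, we can raise the admissible exponent $\gamma$ by one at a time, up to any value less than $n$. ∎

### 2.3. Lemmas about real opers

Call a pair $(P,Q)$ a *datum* if $N_0\ge3$ and, at each principal point, (2.2) holds with $\omega$ as in Lemma 2.1(b). This subsection concerns only data.

A real solution also solves the conjugate equation. Locally, therefore, $\beta=\sum h_{ij}y_i\bar y_j$, where the $y_i$ are holomorphic solutions and $h$ is a constant Hermitian matrix. The opers are regular at $\infty$, so $\beta/|x|^2$ is smooth there. We have
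$$\partial\bar\partial\log|\beta|=-\kappa/\beta^2,\qquad\partial\bar\partial(\beta^2)=4|\partial\beta|^2-2\kappa .\tag{2.3}$$

**Lemma 2.3.** *Let $t$ be a nondegenerate point of multiplicity $n$, and let $\beta$ be a real solution.*

- *If $n=1$, then $\beta/|x-t|$ and $\partial\beta$ are $O(\log^2|x-t|)$.*
- *If $n\ge2$, then $\beta=O(|x-t|^{n-1/2})$ and $\partial\beta=O(1)$, uniformly for bounded $\mu$ and $\kappa$.*

*Proof.* Let $n=1$. The exponents are $\frac12\pm\lambda$. So $\beta$ is a series in monomials $(x-t)^a(\bar x-\bar t)^b$, multiplied by at most two logarithms, with $\operatorname{Re}(a+b)\in\mathbb Z$. Terms with $\operatorname{Re}(a+b)\le0$ cannot occur.

Let $n\ge2$, so that $q=q_\mu$ has a pole of order $2n$ or $2n-1$. By the Liouville–Green theorem [Ol, Ch. 6], a punctured disc is covered by sectors with bases
$$y_\pm\sim q^{-1/4}e^{\pm\int\sqrt q},\qquad y_\pm'\sim\pm q^{1/4}e^{\pm\int\sqrt q},$$
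uniformly for bounded $\mu$. Each of $y_\pm$ grows exponentially in part of its sector. Hence $\beta=2\operatorname{Re}(hy_+\bar y_-)$ with $\kappa=4|h|^2$, and the bounds follow. ∎

We use Ahlfors' comparison argument in the following form. It follows by evaluating $\partial\bar\partial\log(u/b)$ at a maximum.

**Lemma 2.4.** *Let $\kappa>0$. Suppose that $\partial\bar\partial\log u\ge-\kappa/u^2$ where $u>0$, and that $\partial\bar\partial\log b\le-\kappa/b^2$. Then $u/b$ has no local maximum with value greater than $1$.*

Apply this on a disc $|x-t|\le r\le1$ with $t\in D$, taking $u=|\beta|$ and $b=C|x-t|^{1/2-\eta}(2r-|x-t|)$, and let $\eta\to0$. We obtain
$$|\beta|\le C'|x-t|^{1/2},\tag{2.4}$$
where $C'$ depends only on $r$ and on upper bounds for $\kappa$ and for $|\beta|$ on the boundary. The disc may contain other points of $D$, since $\beta$ vanishes there.

**Lemma 2.5.** *Every real solution has $\kappa>0$, and it is determined by its oper up to a scalar.*

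*Proof.* If $\kappa(\beta)\le0$, then $\log|\beta|$ is subharmonic. If there are two independent real solutions, some nonzero complex combination $\beta$ of them has $\partial\beta\,\bar\partial\beta=\beta\,\partial\bar\partial\beta$. This combination is locally of the form $y_1\bar y_2$, so again $\log|\beta|$ is subharmonic.

By Lemma 2.3, the function $\log|\beta|-\frac34\sum n_p\log|x-t_p|$, with the sum over nondegenerate points, extends to a subharmonic function on $\mathbb C$. It tends to $-\infty$ at infinity because $\frac34N_0>2$. This contradicts the maximum principle. ∎

Put $\|\beta\|_\infty=\sup|\beta|/(1+|x|^2)$.

**Lemma 2.6.** *Let data $(P_k,Q_k)$ converge to a datum $(P,Q)$, and let $\beta_k\in\mathcal S_k$ have parameter $\mu^{(k)}$. If $\mu^{(k)}\to\infty$, then $\|\beta_k\|_\infty\to0$. If $\mu^{(k)}$ is bounded, then a subsequence converges in $\|\cdot\|_\infty$ to an element of $\mathcal S$.*

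*Proof.* Suppose that $\|\beta_k\|_\infty$ is bounded below, and put $b_k=\beta_k/\|\beta_k\|_\infty$. Then $\kappa(b_k)$ is bounded. So (2.4) holds uniformly, with centers in $D_k$ approaching the points of $D$.

Let $\mu^{(k)}\to\infty$. By (2.3), $b_k$ is bounded in $H^1_{\rm loc}(\mathbb P^1\setminus D)$. Divide the oper equation by $|\mu^{(k)}|$ and use Rellich's theorem. This gives $b_k\to0$ in $L^2_{\rm loc}$. Since $b_k^2+2\kappa(b_k)|x|^2$ is subharmonic, the convergence is locally uniform. Together with (2.4), this contradicts $\|b_k\|_\infty=1$.

Let $\mu^{(k)}$ be bounded. The lower bound on $\|\beta_k\|_\infty$ is then automatic, since $\kappa(\beta_k)=1$. By the differential equation and (2.4), a subsequence of $b_k$ converges uniformly to a real solution $b$. Finally, $\|\beta_k\|_\infty^{-2}\to\kappa(b)$, which is positive by Lemma 2.5. ∎

**Remark 2.7.** Each $\beta\in\mathcal S$ can be written as $2\operatorname{Im}(y_1\bar y_2)$ with Wronskian $1$. Single-valuedness says that the monodromy in this basis lies in $\mathrm{SL}_2(\mathbb R)$. By the proof of Lemma 2.3, the growth condition at an irregular point says that every subdominant solution is proportional to a real combination of $y_1$ and $y_2$.

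## 3. Hecke operators

### 3.1. Definition

Spaces of polynomials carry Lebesgue measure in the coefficients. We write $d^\times c=dc/|c|^2$, where $dc$ is area measure. The group $K=\mathrm{PU}(2)$ carries Haar measure of mass $\pi$. Put $\Sigma=\{1\le|a|\le2\}\subset R$, and fix a compact neighborhood $U$ of $1$ in $R^\times$.

**Lemma 3.1.** *Let $L$ be a translate of $\mathcal P_{d+1}$, or an affine hyperplane in $\mathcal P_{d+1}$ parallel to $\mathcal P_d$ or to $(z-x)\mathcal P_d$. For $v\in V^\infty$ and measurable $Z\subset\Sigma$,*
$$\int_{L\cap Z}|v|^2\le C\sum_I\int_{UZ}|h^Iv|^2,\tag{3.1}$$
*where $h^I$ runs over a fixed finite set of monomials in the $h(r)$ and $\bar h(r)$. For every $k$,*
$$\|\Omega\cdot\mathsf t(c)v\|_{L^2(L\cap\Sigma)}\le C_k(v)\,|c|^\alpha(1+|c|)^{-k},\tag{3.2}$$
*where $C_k$ is a continuous seminorm. The bounds are uniform in $L$ for $x$ in a compact subset of $\mathbb C\setminus D$.*

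*Proof.* The Sobolev inequality on $U$ gives $|v(a)|^2\le C\sum_I\int_U|h^Iv(ua)|^2du$. So it suffices to show that $(u,a)\mapsto ua$ is a submersion $U\times(L\cap\Sigma)\to R$.

This means that no nonzero $r$ orthogonal to the direction of $L$ satisfies $ra=0$. Such an $r$ lies in $\mathbb C$, $\mathcal P_1$ or $(z-x)^{-1}\mathcal P_1$ respectively. In the last two cases $\deg a\le N-2$, so $P$ cannot divide $a$ times a linear polynomial. This proves (3.1).

Since $\Omega(ua)\asymp\Omega(a)$, we may insert $\Omega^2$ on both sides of (3.1). Then (3.2) follows from Lemma 2.2 by scaling. ∎

The generic bundles of even and odd degree are $\mathcal O\oplus\mathcal O$ and $\mathcal O(1)\oplus\mathcal O$. Their automorphism groups are $G(\mathbb C)$ and $\{\mathsf n(r)\mathsf t(c):r\in\mathcal P_1\}$. The two Hilbert spaces are obtained by averaging $V^\infty$ over these groups.

For the first, put
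$$(v,w)_0=\int_{G(\mathbb C)}(gv,w)\,dg,\qquad dg=\pi^{-2}|c|^{-2}dy\,d^\times c\,dk\quad\text{for }g=\mathsf n(y)\mathsf t(c)k .$$
We have $|(\mathsf t(c)v,w)|\le|c|^\alpha\|\Omega v\|\,\|\Omega^{-1}w\|$ and $\alpha>2$. So the integral converges absolutely, by the Cartan decomposition. We will prove that this form is positive semidefinite. The corresponding completion of $V^\infty$ is $\mathcal H^0$.

Fourier inversion in $y$ gives
$$(v,w)_0=\int_{\mathcal P_{d+1}}W_v\bar w,\qquad W_v(a)=\int_K\int_{\mathbb C^\times}|c|^{-2}(\mathsf t(c)kv)(a)\,d^\times c\,dk.\tag{3.3}$$
The function $W_v$ is smooth on $\mathcal P_{d+1}\cap R^\times$ and satisfies $W_v(ca)=|c|^{-d-1}W_v(a)$. The inner integral transforms under $B(\mathbb C)$ by the modular character, so $W_{gv}=W_v$ for $g\in G(\mathbb C)$.

For the second group, averaging over $\mathsf n(\mathcal P_1)$ restricts a function to $\mathcal P_1^\perp=\mathcal P_d$, and averaging over $\mathsf t(c)$ makes it homogeneous. Thus $\mathcal H^1=L^2(\mathbb P(\mathcal P_d))$ consists of functions with $\phi(cb)=|c|^{-d-1}\phi(b)$. The norm is the $L^2$-norm over monic polynomials. By (3.2), the averaging map
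$$\mathsf p:V^\infty\to\mathcal H^1,\qquad\mathsf p(v)=\int|c|^{-2}\,\mathsf t(c)v\big|_{\mathcal P_d}\,d^\times c,$$
is continuous.

The Hecke modifications of the trivial bundle at $x$ are given by the matrices $\mathsf t(z-x)k$.

**Definition 3.2.** For $x\in\mathbb C\setminus D$ and $v\in V^\infty$, put
$$A_xv=\int_K\mathsf p(\mathsf t(z-x)kv)\,dk,\quad\text{that is,}\quad(A_xv)(b)=|P(x)|\,W_v((z-x)b).$$
Once $A_x:\mathcal H^0\to\mathcal H^1$ is known to be bounded, we set $H_x=\begin{pmatrix}0&A_x^*\\A_x&0\end{pmatrix}$.

The function $x\mapsto A_xv$ is smooth, and $|x|^{-2}A_xv$ is smooth at infinity.

In the setting of [KW], $V$ consists of sections on $\mathbb P^1(R)$. Averaging identifies $\mathcal H^0$ and $\mathcal H^1$ with the $L^2$-spaces on the two components of the moduli space, and $A_x$ becomes a constant multiple of $\int_{\mathbb C}\mathsf n(s)\mathsf t(z-x)\,ds$. This is the operator of [KW], where the two components are in addition identified by means of a simple point.

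### 3.2. The differential equation

We also regard $\phi\in\mathcal H^1$ as the symmetric function $|\operatorname{Nm}b|\,\phi(b)$ of the roots $x_1,\dots,x_d$ of a monic polynomial $b$. Then
$$\|\phi\|^2=\frac1{d!}\int|\phi|^2|\Delta|^2,\qquad\Delta=\det(r_j(x_i)).$$
In the same way, a homogeneous function $W$ on $\mathcal P_{d+1}$ gives a symmetric function $F_W(x_0,\dots,x_d)$. Writing $F_v=F_{W_v}$, we have $A_xv=F_v(x,\cdot)$.

Let $\Delta_i$ be $\Delta$ evaluated at the points $x_0,\dots,x_d$ with $x_i$ omitted. Put
$$\Delta_+=\det\big(x_i^j/P(x_i)\big)_{i,j=0}^d,\qquad T=\partial^2-q_0,\qquad\mathsf L=\sum_{i=0}^d(-1)^i\Delta_iT_i ,$$
where $T_i$ acts on $x_i$. For $a=c\prod_{i=0}^d(z-x_i)$ and $w\in V^\infty$, put
$$\Phi_w=|\operatorname{Nm}a|\,w(a),\qquad\Phi^0_w=\int\Phi_w\,d^\times c,\qquad\Phi_w^1=\int c^{-1}\Phi_w\,d^\times c .$$
A change of variables gives
$$\ell_W(w):=\int_{\mathcal P_{d+1}}Ww=\frac1{(d+1)!}\int F_W\,\Phi^0_w\,|\Delta_+|^2.\tag{3.4}$$

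**Proposition 3.3.** *We have $T_iF_v=\sum_jr_j(x_i)F_{\mathsf G_jv}$, and hence $\mathsf LF_v=0$. Moreover,*
$$\mathsf L\Phi^1_w=\pm i\,\Delta_+\Phi^0_{f(1)w}.\tag{3.5}$$

*Proof.* We have $\Phi_w=(\mathsf t(a)w)(1)$ and
$$\partial_x^2\,\mathsf t(z-x)=\mathsf t(z-x)\big(\mathsf G(x)-e_xf_x\big).$$
The operator $e_{x_i}$ is multiplication by $ia(x_i)/P(x_i)$, which vanishes at our point $a$. Hence $P(x_i)T_i\Phi_w=\Phi_{\Xi(x_i)w}$.

Average this over $c$ and $K$, using that $\Xi$ commutes with $K$. The two top coefficients of $\Xi$ disappear by the invariance of $W_v$. This gives the first assertion.

For (3.5), observe that
$$\tfrac14h_x^2+\tfrac12\partial_xh_x=(h(1)-2)\big(\tfrac14h(1)x^{-2}+\tfrac12h(z)x^{-3}\big)+O(x^{-4}).$$
The operator $h(1)$ acts on $\Phi$ as $2c\,\partial_c$, so $\Phi^1$ kills the image of $h(1)-2$. Also $P(x)e_xf_x$ contributes $ia(x)\Phi_{f_xw}$, whose leading term is $icx^d\Phi_{f(1)w}$. Thus $\Phi^1_{\Xi(x)w}$ is a polynomial in $x$ of degree at most $d$, with leading coefficient $i\Phi^0_{f(1)w}$. Expansion of the determinant $\Delta_+$ gives (3.5). ∎

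Let $\mathcal D\subset\mathcal H^1$ consist of the symmetric test functions supported on tuples of distinct points of $\mathbb C\setminus D$. Define operators $\mathcal G_j$ on $\mathcal D$ by $T_i=\sum_jr_j(x_i)\mathcal G_j$. By Proposition 3.3, these are the Gaudin Hamiltonians in the odd component.

For a real solution $\beta$, put $\Psi_\beta=\beta(x_1)\cdots\beta(x_d)$. The operator $\Delta\mathcal G_j$ is a sum of the $T_i$ multiplied by cofactors that do not depend on $x_i$. Integration by parts therefore gives
$$(\mathcal G_jg,\Psi_\beta)=\mu_j\,(g,\Psi_\beta),\qquad g\in\mathcal D.\tag{3.6}$$

### 3.3. The Liouville identity

Let $W$ be a continuous function on $\mathcal P_{d+1}\cap R^\times$ with $W(ca)=|c|^{-d-1}W(a)$. Call $W$ *moderate* if its $L^2$-norms on the slices $\Sigma\cap\mathcal P_{d+1}\cap\{a(x)=s\}$ are bounded, uniformly in $s$ and locally uniformly in $x\notin D$. By (3.2), $W_v$ is moderate, and $\ell_W$ is continuous on $V^\infty$ for every moderate $W$.

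**Proposition 3.4.** *Let $W$ be moderate, let $\ell_W$ be $G(\mathbb C)$-invariant, and let $w\in V^\infty$. Then $I(x,y)=\big(A_yw,\overline{F_W(x,\cdot)}\big)$ is smooth and symmetric in $x,y$, and*
$$-(\partial_x-\partial_y)(\bar\partial_x-\bar\partial_y)I\,\big|_{y=x}=2\ell_W(w).\tag{3.7}$$

*Proof.* We use Harish-Chandra's limit formula for $\mathfrak{gl}_2(\mathbb C)$ [HC]. It says that for a Schwartz function $\varphi$, the orbital integral
$$O_\varphi(x,y)=\int_K\int_{\mathbb C}\varphi\Big(k^{-1}\begin{pmatrix}y&s\\0&x\end{pmatrix}k\Big)ds\,dk$$
is symmetric, and that
$$-(\partial_x-\partial_y)(\bar\partial_x-\bar\partial_y)O_\varphi|_{y=x}=2\pi^2\varphi(x\cdot1).$$
The constant can be read off from a Gaussian.

Put $w'=\mathsf t\big(\frac{z-y}{z-x}\big)kw$. Unfolding the integral over $c$ in $\mathsf p$ gives
$$I(x,y)=\int_KJ_k(0)\,dk,\qquad J_k(s)=|P(x)|^2\int_{a\in\mathcal P_{d+1},\ a(x)=sP(x)}W\,w' .$$
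By (3.2), the shell $|a|\asymp r$ contributes $O(r^{\alpha-2}(1+r)^{-N'})$ to $J_k(s)$ for any $N'$, uniformly in $s$. By (3.1), on each shell a small neighborhood of $\{\operatorname{Nm}a=0\}$ contributes uniformly little. So $J_k$ is bounded and continuous. The same bounds hold for all derivatives in $y$ and $\bar y$, since these only replace $w'$ by other smooth vectors.

Now put $\varphi(Y)=\ell_W(\rho(z-Y)w)$, for matrices $Y$ with eigenvalues outside $D$. Where the eigenvalues stay in a compact subset of $\mathbb C\setminus D$, all derivatives of $\varphi$ grow polynomially. In $G(R)$ we have
$$\mathsf n\Big(\frac s{z-x}\Big)\,\mathsf t\Big(\frac{z-y}{z-x}\Big)=z-\begin{pmatrix}y&-s\\0&x\end{pmatrix}.$$
Let $\varphi_\eta=e^{-\eta\operatorname{tr}Y^*Y}\varphi$. The invariance of $\ell_W$ and Fourier inversion show that
$$I_\eta:=\pi^{-2}e^{\eta(|x|^2+|y|^2)}O_{\varphi_\eta}$$
is the integral of $\int_KJ_k\,dk$ against a Gaussian approximate identity.

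Hence $I_\eta\to I$ as $\eta\to0$, with locally bounded derivatives of all orders in $y,\bar y$. After a cutoff in trace and determinant, $\varphi_\eta$ is a Schwartz function. So $I_\eta$ is symmetric, and its derivatives in $x,\bar x$ are locally bounded as well. Elliptic estimates now bound the mixed derivatives, so $I_\eta\to I$ in $C^\infty$. The limit formula gives (3.7), since $\varphi(x\cdot1)=\ell_W(w)$. ∎

Taking $W=\overline{W_v}$, we obtain the following.

**Corollary 3.5.** *We have $(A_yw,A_xv)=(A_xw,A_yv)$. For $\phi(x)=A_xv$,*
$$\|\partial\phi\|^2+\|\bar\partial\phi\|^2-2\operatorname{Re}(\partial\bar\partial\phi,\phi)=2(v,v)_0 .\tag{3.8}$$

## 4. Simple points

A *Plancherel measure* for a datum is a measure $\sigma$ on $\mathcal S$, invariant under $\beta\mapsto-\beta$, such that
$$\|g\|^2=\int_{\mathcal S}|(g,\Psi_\beta)|^2d\sigma\qquad\text{for all }g\in\mathcal D .$$

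**Proposition 4.1.** *If $D$ is reduced and all $\lambda_p$ are non-real, then a Plancherel measure exists.*

*Proof.* Smooth vectors of $\rho_p$ are bounded and rapidly decreasing. As $a\to0$ they satisfy
$$v(a)=j_+(v)\theta(a)+j_-(v)\theta(a)^{-1}+o(1)$$
(see [JL, §6]). Up to nonzero factors, $j_\pm$ is evaluation at the $B$-fixed point in the model induced from $\theta^{\pm1}$. We use vectors in the algebraic tensor product $V^{\rm alg}$ of the $V_p^\infty$, which is dense in $V^\infty$. For these, $\|A_xv\|=O(|x-t_p|)$ at every $t_p$.

*Step 1: boundedness.* Let $\phi=A_xv$, $u=\|\phi\|$ and $E=\|\partial\phi\|^2+\|\bar\partial\phi\|^2$. By (3.8), $\partial\bar\partial u^2=2E-2(v,v)_0$. By Cauchy–Schwarz, $|\partial u^2|^2\le2u^2E$. Hence
$$\partial\bar\partial\log u\ge-(v,v)_0/u^2 .$$
Since $N\ge4$, the sphere with orbifold points of order $3$ at $D$ is hyperbolic. Write its metric as a multiple of $b_0^{-2}|dx|^2$, with $\partial\bar\partial\log b_0=-b_0^{-2}$ and $b_0\asymp|x-t_p|^{2/3}$ near $t_p$.

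Lemma 2.4 gives $u\le\sqrt\kappa\,b_0$ for every $\kappa>\max(0,(v,v)_0)$. If $(v,v)_0\le0$, then $u=0$, so $(v,v)_0=0$ by (3.8). Thus the form is positive semidefinite and $\|A_x\|\le b_0(x)$.

*Step 2: commutativity.* Fix $t=t_1$. For $v=v_1\otimes v'$, dominated convergence gives, as $x\to t$,
$$A_xv=|P(x)|\big(\theta(t-x)J_+v+\theta(t-x)^{-1}J_-v+o(1)\big),\tag{4.1}$$
where
$$(J_\pm v)(b)=\int_Kj_\pm(kv_1)\int|c|^{d+1}\theta(cb(t))^{\pm1}(kv')(c(z-t)b)\,d^\times c\,dk .$$

The operators $J_\pm$ have dense range. Indeed, by choosing $v_1$ we can concentrate $k\mapsto j_\pm(kv_1)$ on the diagonal torus of $K$. The map $b\mapsto(z-t)b\bmod P/(z-t)$ is injective on $\mathcal P_d$, so the inner integral at $k=1$ can be any element of $\mathcal D$.

Substitute (4.1) in the symmetry relation of Corollary 3.5 and compare the coefficients of $\theta^{\pm1}$. We get $(J_+w,A_yv)=(A_yw,J_-v)$. Letting $y\to t$, we get $\|J_+v\|=\|J_-v\|$.

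The operator $(x-t)\partial_x$ acts on $\mathsf t(z-x)$ through $h$ of a bounded element of $R$. Hence all logarithmic derivatives of $A_xv$ are $O(|x-t|)$, and (4.1) may be differentiated. Substituting it in (3.8) gives
$$2|\lambda_1P'(t)|^2\big(\|J_+v\|^2+\|J_-v\|^2\big)=(v,v)_0 .$$
So after a common rescaling, $J_\pm:\mathcal H^0\to\mathcal H^1$ are unitary.

Put $B_x=J_+^*A_x$ and $U_0=J_-^*J_+$. Then $B_x^*=U_0B_x$, and taking adjoints shows that $U_0$ commutes with $B_x$. Since $B_x^*B_y$ is symmetric in $x,y$, the $B_x$ are commuting normal operators. By (4.1), their ranges span a dense subspace.

*Step 3: eigenfunctions.* Transport the $B_x$ to $\mathcal H^1$ by $J_+$ and diagonalize them, writing $\mathcal H^1=\int^\oplus\mathcal H_\zeta\,d\zeta$. For almost every $\zeta$, the eigenvalue $b_\zeta(x)$ is a nonzero measurable function, bounded by $b_0$ and proportional to a real function $b$.

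By the Gelfand–Kostyuchenko theorem [Be, Ch. V], for almost every $\zeta$ the map $\mathcal D\to\mathcal H_\zeta$ is given by a nonzero vector-valued distribution $E_\zeta$. For $\phi\in\mathcal H^1$, the function $(A_{x_0}J_+^*\phi)(x_1,\dots,x_d)$ is a limit in $L^2_{\rm loc}$ of functions $F_v$. So it is symmetric and killed by $\mathsf L$. Testing against countably many functions, we see that for almost every $\zeta$ the distribution
$$b(x_0)E_\zeta(x_1,\dots,x_d)$$
has both properties on tuples of distinct points.

The support of $b$ is infinite. Given a tuple of distinct points, choose test functions $\chi_1,\dots,\chi_d$ with $\int b\chi_k=1$, whose supports are disjoint from each other and from the tuple. Exchanging one variable at a time gives $E_\zeta=\xi_\zeta\prod b(x_i)$ near the tuple, with a constant vector $\xi_\zeta$.

Hence $\mathsf L\prod_{i=0}^db(x_i)=0$. Pair this equation in $x_1,\dots,x_d$ with test functions having small disjoint supports and satisfying $\det\big(\int r_jb\chi_k\big)\ne0$. This gives $Tb=(\sum\mu_jr_j)b$ outside their supports. Varying the test functions gives the equation on all of $\mathbb C\setminus D$.

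Since $|b|\le Cb_0$, the function $b$ is a real solution. Normalize it by Lemma 2.5. The image of $\|\xi_\zeta\|^2d\zeta$ on $\mathcal S$, made invariant under the sign change, is a Plancherel measure. ∎

## 5. Taking the limit

We view real solutions as points $(\mu,\beta)$, with the topology given by $\|\cdot\|_\infty$. For a convergent sequence of data, Lemma 2.6 shows that the closure of $\bigcup\mathcal S_k$ is proper over the space of $\mu$. It also shows that limit points as $k\to\infty$ lie in $\mathcal S$.

**Lemma 5.1.** *Let data $(P_k,Q_k)$ with Plancherel measures $\sigma_k$ converge to a datum $(P,Q)$. Then a subsequence of $\sigma_k$ converges vaguely to a Plancherel measure $\sigma$.*

*Moreover, suppose that continuous functions $\Lambda_k$ converge to $\Lambda$ uniformly for bounded $\mu$, and that $\int(1+|\mu|^2)|\Lambda_k|^2d\sigma_k$ is bounded. Then $\int|\Lambda_k|^2d\sigma_k\to\int|\Lambda|^2d\sigma$.*

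*Proof.* Each $\beta\in\mathcal S$ has $(g,\Psi_\beta)\ne0$ for some $g\in\mathcal D$. By compactness, for a bounded set of $\mu$ there are finitely many $g_i\in\mathcal D$ with $\sum|(g_i,\Psi_\beta)|^2\ge1$ on the corresponding part of $\mathcal S_k$, for all large $k$. So the $\sigma_k$ are locally bounded, and a subsequence converges vaguely.

The last assertion holds because the region $|\mu|>M$ contributes $O(M^{-2})$. By (3.6) it applies to $\Lambda_k=(g,\Psi_\beta)$, so the limit is a Plancherel measure. ∎

**Proposition 5.2.** *Every datum without degenerate points has a Plancherel measure.*

*Proof.* A datum can be prescribed point by point. By Hermite interpolation, $Q$ depends continuously on the local prescriptions, even when points collide. We apply Lemma 5.1 repeatedly.

*Simple points.* A reduced datum is a limit of data as in Proposition 4.1.

*Principal points.* Suppose that all points are principal, and use induction on $N$ minus the number of points. Let $t$ have multiplicity $n\ge2$. Replace $nt$ by $(n-1)t+(t+s)$, and near $t$ prescribe the polar part of
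$$\omega_s^2-\tfrac14(x-t)^{-2}-\tfrac14(x-t-s)^{-2},\qquad\omega_s=\omega\cdot\frac{x-t}{x-t-s}.$$
The residue of $\omega_s$ at $t+s$ is $s\,\omega(t+s)$. As a function of $s$ it has a pole at $0$, so it is purely imaginary along a sequence $s\to0$. The residue at $t$ is $\lambda-s\,\omega(t+s)$, which then lies in $\frac12\mathbb Z+i\mathbb R$. We thus obtain data, and they converge to the given one because $2n-2\ge n$.

*Cuspidal points.* Replace $\tilde Q$ by $\tilde Q+s$. The residue of $\varepsilon^{-n}\sqrt{\tilde Q+s}$ is a Laurent polynomial in $\sqrt s$, whose most singular term is a nonzero multiple of $s^{3/2-n}$. So it is purely imaginary along a sequence $s\to0$. For these $s$ the point is principal and satisfies (2.2). ∎

**Corollary 5.3.** *Suppose that no point is degenerate. Then the $\Psi_\beta$, one for each real oper, form an orthogonal basis of $\mathcal H^1$, and $\sigma(\{\beta\})=\frac12\|\Psi_\beta\|^{-2}$. Only finitely many real opers have $\mu$ in a given bounded set.*

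*Proof.* By Lemma 2.3, $\beta r_j\in L^2(\mathbb C)$. Hence $\Psi_\beta\in\mathcal H^1$, and
$$(\Psi_\beta,\Psi_\gamma)=\det\Big(\int\beta\gamma\,r_i\bar r_j\Big).$$
If $\beta$ and $\gamma$ belong to different opers $q$ and $q'$, then
$$\int\beta\gamma\,(q-q')\,\bar r_j=\int\partial\big(\bar r_j(\gamma\,\partial\beta-\beta\,\partial\gamma)\big)=0 ,$$
since the boundary terms vanish by Lemma 2.3. So the determinant is zero.

It follows that $\mathcal S$ is countable. The Plancherel identity then gives completeness and the masses.

An infinite sequence of distinct real opers with bounded $\mu$ would have a subsequence $\beta_k\to\beta$, by Lemma 2.6. The uniform bounds in Lemma 2.3 and (2.4) would give $\Psi_{\beta_k}\to\Psi_\beta$ in $\mathcal H^1$. This contradicts orthogonality. ∎

**Example 5.4.** Let $D$ be one cuspidal point of multiplicity $4$, moved to infinity. Then, for every $a\in\mathbb C$, the bounded real solutions of
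$$\partial^2\beta=(x^3+ax+E)\,\beta,\qquad E\in\mathbb C,$$
taken up to scalars, form an orthogonal basis of $L^2(\mathbb C)$. There is one for each $E$ with real Stokes data.

## 6. Spectral decomposition

For $\beta\in\mathcal S$, let $W_\beta$ be the homogeneous function with $F_{W_\beta}=\prod_{i=0}^d\beta(x_i)$. Put $\ell_\beta=\ell_{W_\beta}$. This functional is always defined on $V_c$.

### 6.1. Nondegenerate ramification

**Proposition 6.1.** *If no point is degenerate, then $(A_yw,\Psi_\beta)=\beta(y)\,\ell_\beta(w)$ for all $w\in V^\infty$.*

*Proof.* By Lemma 2.3, $|W_\beta(a)|\le C\prod_p|a(t_p)|^{-1/2}$ on $\Sigma$. Any $d+2$ evaluation functionals at distinct points are independent on $\mathcal P_{d+1}$. So $W_\beta$ is moderate.

The functional $\ell_\beta$ is $B(\mathbb C)$-invariant, by its support and homogeneity. We show that it kills $f(1)w$; the argument for $\bar f(1)w$ is the same. By (3.4) and (3.5), $\ell_\beta(f(1)w)$ is a constant multiple of
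$$\int F_{W_\beta}\,\bar\Delta_+\,\mathsf L\Phi^1_w .$$
Insert the cutoff $\prod\chi_s(x_i)$, where $\chi_s$ vanishes within distance $s$ of $D$ and equals $1$ beyond distance $2s$. Then integrate by parts. There is no contribution from infinity, because $\Phi_w^1$ is a smooth holomorphic-weight $-\frac12$ density in each variable and $T$ is regular there.

Since $\mathsf LF_{W_\beta}=0$, only commutator terms remain. They are bounded by a constant times
$$\sum_{i,p}\|\Delta_+\Phi^1_w\|_{L^2(|x_i-t_p|\le2s)}\;\|[T,\chi_s]\beta\|_{L^2(|x-t_p|\le2s)}\;\|\Psi_\beta\| .$$
Up to a constant, $\|\Delta_+\Phi_w^1\|$ is the norm of the half-density $\int c^{-1}\mathsf t(c)w\,d^\times c$ on $\mathbb P(\mathcal P_{d+1})$. By (3.2) this norm is finite, even with the weight $\Omega$.

If $n_p\ge2$, the first factor therefore tends to zero, and the second is bounded by Lemma 2.3. If $n_p=1$, then $|a(t_p)|\le Cs|a|$ on the region in question. So the first factor is $O(s^{3/4})$, while the second is $O(\log^2s)$. Letting $s\to0$ proves that $\ell_\beta$ is $G(\mathbb C)$-invariant.

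Proposition 3.4 now shows that $\beta(x)(A_yw,\Psi_\beta)$ is symmetric in $x,y$. So it equals $C\beta(x)\beta(y)$. By (3.7), $C\kappa(\beta)=\ell_\beta(w)$, and $\kappa(\beta)=1$. ∎

Expand $A_xv$ in the basis of Corollary 5.3, and substitute the expansion in (3.8). For $v\in V^\infty$ and $g\in\mathcal D$ we obtain
$$\begin{gathered}(v,v)_0=\int|\ell_\beta(v)|^2d\sigma,\qquad\|A_xv\|^2=\int\beta(x)^2|\ell_\beta(v)|^2d\sigma,\\ (A_xv,g)=\int\beta(x)\,\ell_\beta(v)\,\overline{(g,\Psi_\beta)}\,d\sigma .\end{gathered}\tag{6.1}$$
Propositions 3.3 and 6.1 also give
$$\ell_\beta(\mathsf G_jv)=\mu_j\ell_\beta(v).\tag{6.2}$$
By Lemma 2.6, $\|\beta\|_\infty$ is bounded on $\mathcal S$. So the form $(\,,)_0$ is positive semidefinite, and
$$\|A_xv\|\le C(1+|x|^2)(v,v)_0^{1/2}.\tag{6.3}$$
The constant is uniform along a sequence of data converging to a datum.

### 6.2. Degenerate ramification

**Proposition 6.2.** *Suppose that some point is degenerate. Then $(\,,)_0$ is positive semidefinite and (6.3) holds on $V^\infty$. There is a Plancherel measure for which (6.1) and (6.2) hold for $v\in V_c$.*

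*Proof.* At each degenerate point replace $\tilde Q$ by $\tilde Q+\varepsilon/k$. By Lemma 2.1(c), this gives representations $\rho_k$ on $L^2(R)$ with no degenerate points, converging strongly to $\rho$.

Let $w\in V_c$ and $g\in G(R)$. The Lie algebra acts on $V_c$ by differential operators whose coefficients converge. So $\rho_k(g)w\to\rho(g)w$, together with all derivatives along $B(R)$.

The weight $\Omega$ of $\rho$ involves only the unchanged factors. Therefore Lemma 2.2 and (3.2) hold for these vectors with this weight, uniformly in $k$ and locally uniformly in $g$. By (3.1) and dominated convergence, their images under $A_x$ converge in $\mathcal H^1$. Their pairings $(\,,)_0$ converge as well.

Positivity and (6.3) thus pass to the span of the vectors $\rho(g)w$. This span is a dense invariant subspace of $V$ contained in $V^\infty$, so it is dense in $V^\infty$ by Poulsen's theorem [Pou]. Hence both properties hold on $V^\infty$.

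Take a limiting Plancherel measure as in Lemma 5.1, and let $v\in V_c$. The function $\ell_\beta(v)$ is continuous in $\beta$. By (6.1) and (6.2) for $\rho_k$, the integrals $\int(1+|\mu|^2)|\ell_\beta(v)|^2d\sigma_k$ are bounded. The numbers $\beta(x)$ are also uniformly bounded. So Lemma 5.1 and polarization allow us to pass to the limit in (6.1). Equation (6.2) passes to the limit by continuity. ∎

### 6.3. Proof of Theorem 1.1

Let $\gamma(x_0;x_1,\dots,x_d)$ be a test function supported on tuples of distinct points and symmetric in $x_1,\dots,x_d$. Choose $w\in V_c$ such that $\Phi_w^0|\Delta_+|^2$ is the sum over $i$ of $\gamma(x_i;\cdot)|\Delta_i|^2$. By (3.3) and (3.4),
$$(v,w)_0=\int(A_xv,\gamma(x;\cdot))\,dx,\qquad\ell_\beta(w)=\int\beta(x)\,(\gamma(x;\cdot),\Psi_\beta)\,dx.\tag{6.4}$$
Such $\gamma$ are dense in the space of compactly supported $L^2$-functions of $x$ with values in $\mathcal H^1$.

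We first show that $V_c$ is dense in $\mathcal H^0$. If $\xi\perp V_c$, then (6.4) gives $A_x\xi=0$ for all $x$. Choose $v_k\in V^\infty$ with $v_k\to\xi$, and let $w\in V^\infty$. The symmetric functions $(A_yw,A_xv_k)$ tend to zero with all derivatives in $y,\bar y$. As in Proposition 3.4, they tend to zero in $C^\infty$. By (3.7), $(w,\xi)_0=0$, so $\xi=0$.

The maps $v\mapsto\ell_\beta(v)$ and $g\mapsto(g,\Psi_\beta)$ therefore extend to isometries
$$\mathcal F_0:\mathcal H^0\to L^2(\mathcal S,\sigma),\qquad\mathcal F_1:\mathcal H^1\to L^2(\mathcal S,\sigma).$$
Their images have opposite parity under $\beta\mapsto-\beta$, so they are orthogonal.

By (6.1), $\mathcal F_1A_xv$ is the projection of $\beta(x)\mathcal F_0v$ to the image of $\mathcal F_1$, and the two have the same norm. Hence
$$\mathcal F_1A_x=\beta(x)\mathcal F_0 .$$
By (6.4), multiplication by $\beta(x)$ also maps the image of $\mathcal F_1$ into that of $\mathcal F_0$. Here we use that $\mathcal S$ is equicontinuous, which follows from Lemma 2.6.

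So the image of $\mathcal F_0\oplus\mathcal F_1$ is invariant under all the functions $\beta(x)$. These functions separate the points of $\mathcal S$, so the image is $L^2$ of a measurable subset. No $\beta$ has $(g,\Psi_\beta)=0$ for all $g$ in a countable dense subset of $\mathcal D$. Thus the subset has full measure, and $\mathcal F_0\oplus\mathcal F_1$ is unitary.

This isomorphism takes $H_x$ to multiplication by $\beta(x)$. Equicontinuity gives norm-continuity, and (3.6) and (6.2) give the assertion about the Gaudin Hamiltonians. This proves (1).

Part (2) follows from Corollary 5.3, together with the fact that $\|\beta\|_\infty\to0$ as $\mu\to\infty$.

For (3), let $t$ be a degenerate point of multiplicity $n$, and suppose that $\beta$ is an atom of $\sigma$. Then $g\mapsto(g,\Psi_\beta)$ is bounded, so $\Psi_\beta\in\mathcal H^1$. Fixing generic $x_2,\dots,x_d$, we find that $\beta/P$ is square-integrable near $t$. Thus, on the annuli $|x-t|\asymp s$,
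$$\int\beta^2=o(s^{2n}).$$
On these annuli $|q_\mu|\le Cs^{2-2n}$. The interior elliptic estimate for $\partial^2\beta=q_\mu\beta$, applied on discs of radius comparable to $s^{n-1}$, gives
$$\int|\partial\beta|^2=o(s^2).$$
Now integrate the second identity in (2.3) against a bump function at scale $s$ supported in the annulus. We get $\kappa(\beta)s^2=o(s^2)$, which contradicts $\kappa(\beta)=1$.

So $\sigma$ has no atoms. A multiplication operator on a space without atoms is compact only if it is zero. ∎
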